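\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\bk}{\mathbf{k}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Periodic Points of Primitive Translation Surfaces}
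\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a primitive translation surface of genus $g\ge 2$ has at most $50(g-1)$ periodic points, whatever the rank and dimension of its orbit closure. The order of growth is optimal. We deduce that for $g\ge 54$ the largest number of periodic points on a genus $g$ surface that does not cover a torus is exactly $g^2+2g+6$ for even $g$ and $g^2+2g+5$ for odd $g$. Only covers of golden eigenforms attain it.
\end{abstract}

\maketitle

\section{Introduction}

A point of a translation surface $(X,\omega)$ is \emph{periodic} if it is a zero of $\omega$, or if marking it does not raise the dimension of the $\GL^+(2,\RR)$-orbit closure. On a Veech surface these are the points with finite orbit under the affine group. The standard examples are the fixed points of a hyperelliptic or Prym involution that negates $\omega$. Eskin--Filip--Wright \cite{EFW} proved that there are finitely many periodic points unless $(X,\omega)$ covers a torus. They have since been determined on several explicit families, such as the Prym eigenforms in minimal strata treated by Freedman \cite{Freedman}.

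Orbit closures are far from being classified, so one would like to control periodic points without knowing the orbit closure. Call $(X,\omega)$ \emph{primitive} if it admits no translation covering of degree greater than one onto another surface. Every surface that is not a torus cover covers a primitive surface of genus at least two. Our main result applies to all of these:

\begin{theorem}\label{thm:main}
A primitive translation surface of genus $g\ge2$ with $s$ distinct zeros has at most
\[
38(g-1)+6s\ \le\ 50(g-1)
\]
periodic points, counting the zeros.
\end{theorem}

The proof is summarized in \S\ref{subsec:overview}. Linear growth is optimal, since a hyperelliptic surface has $2g+2$ Weierstrass points. The main point is that the dimension of the orbit closure, which can be of order $g$, does not enter the bound.

Primitivity cannot be dropped. Each branch point of a cover can create two whole fibers of periodic points. Theorem \ref{thm:main} shows that this is the only source of superlinear growth, and it lets us solve the extremal problem exactly in large genus. Recall that a \emph{golden eigenform} is a genus two eigenform of discriminant $5$.

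\begin{theorem}\label{thm:max}
Let $g\ge54$. The largest number of periodic points on a genus $g$ translation surface that is not a torus cover is
\[
\begin{cases} g^2+2g+6,& g\text{ even},\\ g^2+2g+5,& g\text{ odd}.\end{cases}
\]
Every surface attaining this number is a translation cover of a golden eigenform.
\end{theorem}

\subsection*{Applications of Theorem \ref{thm:main}}

\begin{itemize}
\item \textbf{Holomorphic sections}:
Let $\cM$ be the orbit closure of a primitive surface. Consider the universal curve over a connected finite unramified cover of the smooth locus of $\cM$. By the Schwarz lemma and Teichm\"uller's uniqueness theorem, a holomorphic section is $\GL^+(2,\RR)$-equivariant (see Apisa \cite{ApisaStrata}). Its value on a surface with dense orbit is therefore periodic. Finitely many distinct sections take distinct values somewhere on any dense orbit, so we obtain:

\begin{corollary}
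Such a family of genus $g\ge 2$ curves has at most $50(g-1)$ holomorphic sections.
\end{corollary}

\item \textbf{Finite blocking and illumination}:
Two points are \emph{finitely blocked} if some finite set meets the interior of every straight segment between them. Points that do not illuminate each other are a special case. On a primitive surface of genus at least two, Apisa--Wright \cite[Theorem 3.6]{AW} show that finitely blocked points are both periodic, or equal, or exchanged by an involution negating $\omega$. There is at most one such involution, and it preserves the periodic points. Hence:

\begin{corollary}\label{cor:block}
On a primitive surface of genus $g\ge2$, each point is finitely blocked from at most $50(g-1)$ points. In particular, it illuminates all but at most $50(g-1)$ points.
\end{corollary}

\item \textbf{Billiards}:
Let $P$ be a rational $n$-gon whose angles, divided by $\pi$, have least common denominator $k$. Its unfolding has genus $g$ with $g-1<k(n-2)/2$, and each point of $P$ other than a vertex has at least $k$ lifts. If two points of $P$ are finitely blocked, so are any two of their lifts. Corollary \ref{cor:block} then gives a bound that is independent of the angles:

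\begin{corollary}
Suppose the unfolding of a rational $n$-gon is primitive of genus at least two. Away from the vertices, each point is finitely blocked from fewer than $25(n-2)$ points.
\end{corollary}
\end{itemize}

\subsection*{Previous Work}
For nonarithmetic Veech surfaces, finiteness is due to Gutkin--Hubert--Schmidt \cite{GHS} and M\"oller \cite{Moller}. M\"oller showed that periodic points are torsion in a factor of the Jacobian. Using work of Buium \cite{Buium}, he deduced a bound that depends only on $g$ but grows very quickly. Shinomiya \cite{Shinomiya} gave bounds that also involve the Veech group. For algebraically primitive Veech surfaces, M\"oller's theorem and Looper--Silverman--Wilms \cite{LSW} give a bound quadratic in $g$. For general orbit closures, Baldi--Urbanik \cite{BU} made the finiteness theorem of \cite{EFW} effective, in the sense of giving an algorithm.

Periodic points have been classified in genus two \cite{Moller,ApisaTwo}, on strata \cite{ApisaStrata,AW}, on regular polygon surfaces \cite{ASZ}, on Ward surfaces \cite{BWright}, and on Prym eigenforms in minimal strata \cite{Freedman}. An algorithm for individual Veech surfaces appears in \cite{CEFL}.

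Our starting point is Filip's extension \cite{FilipSplit} of M\"oller's torsion theorem. Turning torsion conditions into algebraic differential equations is the method of Manin \cite{Manin} and Buium \cite{Buium}. The count in \S\ref{sec:slopes} adapts the usual formula for tangencies between a curve and a foliation \cite{Brunella}. The new step is the construction in \S\ref{subsec:cubic} of a single cubic equation, which removes all the unknown coefficients at once and is nontrivial because of primitivity.

\begin{remark}
We do not expect the numbers $50$ and $54$ to be sharp. A generic golden eigenform has ten periodic points, so the best constant in Theorem \ref{thm:main} lies between $10$ and $50$. Our method counts periodic points without locating them. In particular, it does not settle the question in \cite{Freedman} about gothic Veech surfaces.
\end{remark}

\subsection*{Outline of Paper}
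In \S\ref{sec:background} we recall the results we use and set up derivatives in flat coordinates. In \S\ref{sec:slopes} we bound the number of marked points that can satisfy a cubic equation in their velocity. In \S\ref{sec:proof} we construct such an equation and prove Theorem \ref{thm:main}. In \S\ref{sec:covers} we pass to covers and prove Theorem \ref{thm:max}. The construction needs an auxiliary holomorphic form, which we call \emph{good}. Appendix \ref{app:good} uses multi-twists to produce one in rank one.

\section{Background}\label{sec:background}

\subsection{Invariant Subvarieties}
Let $\Sigma$ be the set of zeros of $\omega$, and let $S=\{z_1,\dots,z_n\}$ consist of $\Sigma$ and finitely many regular \emph{marked points}. Write $m_i\ge0$ for the order of $\omega$ at $z_i$. The class $[\omega]\in H^1(X,S;\CC)$ gives local coordinates on the marked stratum. As usual, we pass to finite covers to remove orbifold points.

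An orbit closure $\cN$ is an immersed submanifold, locally defined by real linear equations \cite{EM,EMM}, and it is algebraic \cite{FilipSplit}. We call it an \emph{invariant subvariety} and write $V\subset H^1(X,S;\CC)$ for its tangent space. Let $\pr$ be the projection to absolute cohomology. The \emph{rank} of $\cN$ is $r=\frac12\dim\pr(V)$.

\begin{theorem}[Wright \cite{WrightField}, Filip \cite{FilipSS,FilipSplit}]\label{thm:filip}
The space $V$ is defined over a totally real number field $\bk$. For an embedding $\sigma\colon\bk\to\RR$, let $F^\sigma$ be the space of holomorphic $1$-forms whose relative classes lie in the Galois conjugate $V^\sigma$. Then $F^\sigma$ has dimension $r$, varies holomorphically over $\cN$, and satisfies
\[
\pr(V^\sigma)=\pr(F^\sigma)\oplus\overline{\pr(F^\sigma)}.
\]
\end{theorem}

The statement about absolute classes is in \cite{FilipSS}. A holomorphic form with absolute class in $\pr(V^\sigma)$ has relative class in $V^\sigma$ by the torsion theorem \cite[Theorem 1.3 and Remark 1.5]{FilipSplit}, which says that it satisfies the conjugates of the equations defining $\cN$.

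These results, and those of \cite{WrightCyl} used in the appendix, are usually stated without marked points. To apply them to marked surfaces, pass to the cover with deck group $H_1(X\setminus S;\ZZ/2)$. It is ramified over every point of $S$ when $|S|\ge2$. Taking this cover is a finite equivariant map to an unmarked stratum, given by pullback in period coordinates.

\subsection{Periodic Points}
We write $\Per(X)$ for the set of periodic points of $(X,\omega)$.

\begin{lemma}\label{lem:inject}
Suppose that all marked points of $(X,\omega,S)$ are periodic, and let $\cN$ be its orbit closure. Then the tangent space $V$ injects into $H^1(X,\Sigma;\CC)$.
\end{lemma}

\begin{proof}
Let $\cM$ be the orbit closure of $(X,\omega)$, and let $\cN_p$ be that of $(X,\omega,p)$ for a marked point $p$. They have the same dimension, so the fibers of $\cN_p\to\cM$ are discrete \cite[Lemma 2.1]{AW}. As $\cN$ maps into every $\cN_p$, the fibers of $\cN\to\cM$ are discrete too. In period coordinates this map is the linear map $V\to H^1(X,\Sigma;\CC)$.
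\end{proof}

The next two theorems are used only in \S\ref{sec:covers}. A \emph{point marking} over $\cM$ is an invariant subvariety of marked surfaces with dense image in $\cM$. Every point marking is a fiberwise union of irreducible ones \cite[\S1]{AW}.

\begin{theorem}[Apisa--Wright {\cite[Theorem 1.3]{AW}}]\label{thm:AW}
Suppose that $\cM$ does not consist of torus covers. Every surface in an irreducible point marking over $\cM$ with more than one marked point has a covering map to a half-translation surface that sends all its marked points to one point.
\end{theorem}

\begin{theorem}[M\"oller \cite{Moller}, Apisa \cite{ApisaTwo}]\label{thm:two}
The periodic points of a primitive genus two surface are its zeros, its Weierstrass points and, on the golden eigenform locus, the two golden points. Thus a surface with dense orbit in the golden eigenform locus in $\Omega\cM_2(1,1)$ has ten periodic points. No primitive genus two surface has more, and one that is not a golden eigenform has at most eight.
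\end{theorem}

\subsection{Derivatives in Flat Coordinates}\label{subsec:derivatives}
Let $U$ be a small open set of smooth points of $\cN$, identified with an open subset of $V$. Let $\cX\to U$ be the universal curve, so that the form on the fiber over $u$ has class $[\omega]=u$.

Suppose that $\eta$ is a holomorphic family of holomorphic $1$-forms on the fibers, with relative classes in a fixed subspace $V'\subset H^1(X,S;\CC)$. At each $u\in U$ we have the linear map
\[
B\colon V\to V',\qquad Bw=\partial_w[\eta].
\]
Put
\[
f=\frac{\eta}{\omega},\qquad z=\int_{z_i}\omega,\qquad W=\int_{z_i}\eta.
\]
The functions $z$ and $W$ depend on a \emph{branch}, meaning a base point in $S$ and a homotopy class of paths from it.

Away from the zeros of $\omega$, the pair $(z,u)$ is a system of local coordinates on $\cX$. A subscript $z$ denotes the derivative in $z$. A subscript $w\in V$ denotes the derivative in the direction $w$ with $z$ held fixed. For example, $W_z=f$.

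Two branches differ by a class $\gamma\in H_1(X,S;\ZZ)$. Marking the second with a star, we have $z^*=z+u(\gamma)$ and $W^*=W+[\eta](\gamma)$. The chain rule gives
\begin{equation}\label{eq:branch}
W^*_w=W_w+(Bw)(\gamma)-w(\gamma)\,f .
\end{equation}

Near $z_i$ there is a \emph{local branch}, based at $z_i$. In it we can write $z=\zeta^{m_i+1}$, where $(\zeta,u)$ are holomorphic coordinates on $\cX$. The function $W$ vanishes at $\zeta=0$ for every $u$. Therefore
\begin{equation}\label{eq:orders}
W=O(\zeta),\qquad W_w=O(\zeta),\qquad f=O(\zeta^{-m_i}).
\end{equation}

\section{Marked Points on a Curve of Slopes}\label{sec:slopes}

Assume that $g\ge2$. Fix $u_0\in U$ and a \emph{real} vector $v\in V$ with $\pr(v)\ne0$. Restrict $\cX$ to the line $u_0+\tau v$, with $\tau$ in a small disk $\DD$, and call its fibers $X_\tau$. We will freely replace $\DD$ by a smaller disk, possibly with a different center.

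A point moving in this family has a velocity $\partial_\tau+y\,\partial_z$, and we call $y$ its \emph{slope}. A change of branch replaces $y$ by $y+v(\gamma)$. The slopes thus form a bundle of affine lines over the complement of the zeros, with local coordinates $(z,\tau,y)$. On it there is a well-defined vector field
\[
D=\partial_\tau+y\,\partial_z .
\]
The functions $y$ and $z-\tau y$ are constant along $D$. Each marked point gives an integral curve of $D$, namely the curve $z=y=0$ in its local branch.

Near a zero $z_i$, use the local branch and put $\tilde y=y/z$. In the coordinates $(\zeta,\tau,\tilde y)$,
\begin{equation}\label{eq:Dlocal}
D=\partial_\tau+\frac{\tilde y}{m_i+1}\,\zeta\partial_\zeta-\tilde y^2\partial_{\tilde y}.
\end{equation}

\begin{proposition}\label{prop:count}
Let $G$ be a holomorphic function on the bundle of slopes with the following properties.
\begin{enumerate}
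\item It is a polynomial of degree exactly three in $y$.
\item Near each zero $z_i$, the function $\zeta^{m_i-1}G$ is a polynomial in $\tilde y$ whose coefficients are holomorphic in $(\zeta,\tau)$.
\item It vanishes along the integral curve of every marked point.
\end{enumerate}
Then there are at most $38(g-1)+5s$ marked points.
\end{proposition}

We first compactify. Extend the bundle of slopes over the zeros using the coordinate $\tilde y$, and add a section $E$ at infinity. This gives a family $\cP\to\DD$ of ruled surfaces $\cP_\tau\to X_\tau$. For each zero $z_i$, let $F_i\subset\cP$ be the divisor lying over it. In both kinds of chart, $D$ is holomorphic except for a simple pole along $E$.

\begin{lemma}\label{lem:transverse}
The vector field $D$ is not tangent to any irreducible divisor $H\subset\cP$ that dominates $\DD$, other than possibly $E$ and the $F_i$.
\end{lemma}

\begin{proof}
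Suppose first that $H$ lies over a curve in $\cX$. Near a general point it has an equation $z-\varphi(\tau)=0$, and $D(z-\varphi)=y-\varphi'$ does not vanish identically on $H$.

Otherwise $H$ maps onto $\cX$. Let $Z$ be its normalization. After shrinking $\DD$, the map $Z\to\DD$ is a smooth family of compact Riemann surfaces, and each component of $Z_\tau$ maps onto $X_\tau$. The function $y$ is meromorphic on $Z$ and is defined up to additive constants. We may assume that its poles form disjoint sections over $\DD$.

Suppose that $D$ is tangent to $H$. Then the two first integrals $z-\tau y$ and $y$ are dependent on $Z$. In local coordinates $(\xi,\tau)$ on $Z$, this says
\[
0=d(z-\tau y)\wedge dy=\bigl(\partial_\xi z\,\partial_\tau y-\partial_\tau z\,\partial_\xi y+y\,\partial_\xi y\bigr)\,d\xi\wedge d\tau .
\]
The function $z$ is holomorphic. If $y$ had a pole of order $j\ge1$ along $\xi=0$, the last term would have a pole of order $2j+1$, and the other two would have poles of order at most $j+1$. So $y$ has no poles.

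It follows that $dy$ is a holomorphic $1$-form on each component of $Z_\tau$. Its periods are the values of $v$ on a finite index subgroup of $H_1(X_\tau;\ZZ)$. They are real and not all zero, which is impossible for a holomorphic form.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
The function $1/y$ gives a global meromorphic section of the conormal bundle of $E_\tau$. It is nonzero and finite away from $\Sigma$. Since $1/y=z^{-1}(1/\tilde y)$, it has a pole of order $m_i+1$ at each zero $z_i$. Hence
\[
e:=E_\tau^2=\sum_{z_i\in\Sigma}(m_i+1)=2g-2+s .
\]
In particular, $E_\tau$ has nonnegative intersection with every curve on $\cP_\tau$.

By (1) and (2), $G$ is a holomorphic section of $\cO\bigl(3E+\sum_{z_i\in\Sigma}(m_i-1)F_i\bigr)$ whose zero divisor does not contain $E$. We may assume that it contains no fiber $\cP_\tau$. Its intersection number with $E_\tau$ is
\[
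h_0=3e+(2g-2-s)=8(g-1)+2s .
\]

Let $H$ be the reduced union of the components of this divisor other than the $F_i$. Let $a$ be the degree of $H_\tau$ over $X_\tau$, and let $h=H_\tau\cdot E_\tau$. Then $a\le3$ and $h\le h_0$.

Applying $D$ to local equations of $H$ defines a holomorphic section of $\cO(H+E)|_H$. By Lemma \ref{lem:transverse} it vanishes identically on no component of $H$. For general $\tau$ it therefore has isolated zeros on $H_\tau$. By (3), the integral curve of each marked point lies in $H$, so the section vanishes along that curve. The number of marked points is thus at most $H_\tau\cdot(H_\tau+E_\tau)$.

Numerically, $H_\tau$ is the sum of $aE_\tau$ and $h-ae$ fibers of the ruling. Hence
\[
H_\tau\cdot(H_\tau+E_\tau)=(2a+1)h-a^2e\le(2a+1)h_0-a^2e .
\]
Since $h_0\ge3e$, the right side increases with $a$ for $0\le a\le3$. It is therefore at most $7h_0-9e=38(g-1)+5s$.
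\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Overview of the proof}\label{subsec:overview}
We mark finitely many periodic points and choose a second holomorphic form $\eta$ from Theorem \ref{thm:filip}. At a marked point, $z$ and $W$ are constant linear combinations of the periods of $\omega$ and of $\eta$ respectively. The coefficients are unknown, and their number grows with $\dim\cN$. Eliminating them by a determinant would give an equation whose degree grows with $\dim \cN$.

Instead we differentiate in an arbitrary direction $w\in V$, and then once and twice along a fixed line. This gives two linear systems for the unknowns. Their matrices are $M_1-Df/f$ and $M_2-D^2f/f$, where $M_1$ and $M_2$ depend only on the surface. The scalar terms disappear from the commutator. For a suitable $w$, what remains is one equation $G=0$, cubic in the slope.

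The leading coefficient of $G$ measures how the plane curve parametrized by $(f,f_z)$ moves in the direction $w$. On a primitive surface this curve determines $(X,\omega)$, so the coefficient is nonzero. Proposition \ref{prop:count} then applies.

\subsection{Good Forms}
Call a family $\eta$ as in \S\ref{subsec:derivatives} \emph{good} if, at every point of $U$, the function $f$ is nonconstant and $B\colon V\to V'$ is an isomorphism.

\begin{lemma}\label{lem:good}
If $\cN$ does not consist of torus covers, then some nonempty open set $U\subset\cN$ carries a good family.
\end{lemma}

\begin{proof}
Suppose that $r\ge2$, and take $V'=V$. By Theorem \ref{thm:filip} there is a local holomorphic family $\eta$ with classes in $V$ that is independent of $\omega$. Since $\partial_w[\omega]=w$, replacing $\eta$ by $\eta+c\,\omega$ replaces $B$ by $B+c$. At a given point this is invertible for all but finitely many $c\in\CC$, and it stays invertible nearby. For $r=1$, see Appendix \ref{app:good}.
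\end{proof}

\subsection{Primitivity}
For $w\in V$, put
\[
\Lambda(w)=f_z\,f_{zw}-f_{zz}\,f_w=f_z^2\,\bigl(f_w/f_z\bigr)_z .
\]
A change of branch alters $f_w$ by a constant multiple of $f_z$. So $\Lambda(w)$ is a well-defined meromorphic function on each fiber, and it is linear in $w$.

\begin{lemma}\label{lem:primitive}
Let $\cN$ be the orbit closure of a primitive surface of genus $g\ge2$ with periodic marked points, and let $\eta$ be a good family over $U\subset\cN$. Then $\Lambda$ is injective at every point of some nonempty open subset of $U$.
\end{lemma}

\begin{proof}
Injectivity is an open condition, so suppose that it fails everywhere. On a smaller open set $\Lambda$ has constant rank, and its kernel has a nowhere vanishing holomorphic section $w$. On a fixed branch we then have $f_w=\kappa f_z$, where $\kappa$ is a holomorphic function of $u$ alone.

The orbit of the given surface is dense and consists of primitive surfaces. Choose an integral curve $u(\epsilon)$ of $w$ such that $u(0)$ is primitive. If $c(\epsilon)$ solves $c'=-\kappa$, then the germ
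\[
z\longmapsto f\bigl(z+c(\epsilon),u(\epsilon)\bigr)
\]
is independent of $\epsilon$. Hence the image of $(f,f_z)\colon X_{u(\epsilon)}\to\PP^1\times\PP^1$ is a fixed irreducible curve. Let $X'$ be its normalization.

The functions $f$ and $f_z$ descend to $X'$, and so does the form $\omega=df/f_z$. The resulting form $\omega'$ is independent of $\epsilon$. It is holomorphic because its pullback is. Thus every $X_{u(\epsilon)}$ is a translation cover of $(X',\omega')$.

At $\epsilon=0$ the cover has degree one, so $X'$ has genus $g$. As $g\ge2$, all of these covers are isomorphisms. The periods of $\omega$ relative to $\Sigma$ then stay in a fixed countable set, so they are constant. This means that $w$ maps to zero in $H^1(X,\Sigma;\CC)$, contrary to Lemma \ref{lem:inject}.
\end{proof}

\subsection{The Cubic}\label{subsec:cubic}
Let $\eta$ be good, and restrict to a line $u_0+\tau v$ as in \S\ref{sec:slopes}. Define endomorphisms $M_1,M_2$ of $V$, holomorphic in $\tau$, by
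\[
\partial_\tau B=BM_1,\qquad \partial_\tau^2B=BM_2 .
\]
For a constant vector $w\in V$ and a choice of branch, define
\begin{align*}
\beta_1(w)&=f\cdot DW_w-Df\cdot W_w,\\
\beta_2(w)&=f\cdot D^2W_w-D^2f\cdot W_w,\\
\beta_3(w)&=Df\cdot D^2W_w-D^2f\cdot DW_w .
\end{align*}
These are polynomials in $y$ of degrees at most $1$, $2$ and $3$. They are linear in $w$. When we evaluate them on a vector that depends on $\tau$, the vector is substituted after the derivatives are taken.

Consider the linear map
\[
B(M_1M_2-M_2M_1)\colon V\longrightarrow V'/\CC[\eta].
\]
Its target has dimension $\dim V-1$, so it has a kernel. After shrinking $\DD$, we can choose a nowhere vanishing holomorphic vector $w=w(\tau)$ and a holomorphic function $c=c(\tau)$ with
\begin{equation}\label{eq:kernel}
B(M_1M_2-M_2M_1)\,w=c\,[\eta].
\end{equation}
Define
\[
G=\beta_3(w)+\beta_1(M_2w)-\beta_2(M_1w)-c\,fW .
\]

\begin{lemma}\label{lem:cubic}
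The function $G$ is independent of the branch. It has degree at most three in $y$, and the coefficient of $y^3$ is $\Lambda(w)$. It satisfies conditions (2) and (3) of Proposition \ref{prop:count}.
\end{lemma}

\begin{proof}
Change the branch by $\gamma$, and write $\langle w'\rangle=(Bw')(\gamma)$ for $w'\in V$. The function $f$ and the vector field $D$ do not depend on the branch. Applying $D$ to \eqref{eq:branch}, we see that $W_{w'}$, $DW_{w'}$ and $D^2W_{w'}$ increase by
\[
\langle w'\rangle-w'(\gamma)f,\qquad \langle M_1w'\rangle-w'(\gamma)Df,\qquad \langle M_2w'\rangle-w'(\gamma)D^2f .
\]
The terms containing $w'(\gamma)$ cancel in each $\beta_j$. The four terms of $G$ therefore increase as follows:
\begin{align*}
\beta_3(w)&:\quad Df\,\langle M_2w\rangle-D^2f\,\langle M_1w\rangle,\\
\beta_1(M_2w)&:\quad f\,\langle M_1M_2w\rangle-Df\,\langle M_2w\rangle,\\
-\beta_2(M_1w)&:\quad -f\,\langle M_2M_1w\rangle+D^2f\,\langle M_1w\rangle,\\
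-c\,fW&:\quad -c\,f\,[\eta](\gamma).
\end{align*}
The total is
\[
f\cdot\bigl(B(M_1M_2-M_2M_1)w-c\,[\eta]\bigr)(\gamma),
\]
which is zero by \eqref{eq:kernel}.

Only $\beta_3(w)$ contributes to the coefficient of $y^3$. Since $W_z=f$, that coefficient is $f_zf_{zw}-f_{zz}f_w=\Lambda(w)$.

For the remaining claims we may use the local branch at any point of $S$. Every term of $G$ is, up to a holomorphic function of $\tau$, a product of one factor $D^jf$ and one factor $W$ or $D^jW_{w'}$, with $0\le j\le2$.

At a zero $z_i$, formula \eqref{eq:Dlocal} shows that $D$ preserves polynomials in $\tilde y$ and does not lower their order in $\zeta$. By \eqref{eq:orders}, the first factor has order at least $-m_i$ and the second has order at least $1$. This proves (2).

At a marked point, $W$ and $W_{w'}$ vanish along the integral curve $z=y=0$. So do their derivatives along $D$. The second factor of every term thus vanishes on this curve, which proves (3).
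\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(X,\omega)$ be primitive of genus $g\ge2$. Mark any finite set of regular periodic points, and let $\cN$ be the resulting orbit closure. The surface is not a torus cover, so Lemmas \ref{lem:good} and \ref{lem:primitive} give an open set $U\subset\cN$ with a good family for which $\Lambda$ is injective.

Choose $u_0\in U$, take $v=\operatorname{Re}u_0$, and form $G$. Since $w\ne0$, we have $\Lambda(w)\not\equiv0$. By Lemma \ref{lem:cubic}, all the hypotheses of Proposition \ref{prop:count} hold. We have therefore marked at most $38(g-1)+5s$ points. Adding the $s\le2g-2$ zeros gives the theorem.
\end{proof}

\section{Proof of Theorem \ref{thm:max}}\label{sec:covers}

Suppose that $(X,\omega)$ is not a torus cover. Choose a translation covering $\pi\colon X\to Y$ of maximal degree $\delta$. Then $Y$ is primitive, of genus $g_0\ge2$. Let $\Br\subset Y$ be the set of branch values.

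The surface $Y$ has at most one involution that negates its $1$-form, because the product of two would be a translation automorphism. Let $J$ be this involution if it exists, and the identity otherwise. The following is a direct consequence of the work of Apisa--Wright.

\begin{lemma}\label{lem:cover}
We have $\Per(X)=\pi^{-1}\bigl(\Per(Y)\cup\Br\cup J(\Br)\bigr)$.
\end{lemma}

\begin{proof}
Zeros of $X$ lie over zeros of $Y$ or over $\Br$, so consider a regular point $p\in X$. Put $q=\pi(p)$.

Covers of the type of $\pi$ form a finite equivariant cover of the stratum of $(Y,\Br)$. This space of covers maps algebraically, with finite fibers, to the stratum of $X$. Hence the orbit closures of $X$ and of $(Y,\Br)$ have the same dimension. The same holds for $(X,p)$ and $(Y,\Br\cup\{q\})$. So $p$ is periodic exactly when marking $q$ does not raise the dimension of the orbit closure of $(Y,\Br)$. This is the case if $q\in\Per(Y)\cup\Br\cup J(\Br)$.

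Suppose that $q$ is not in this set. Decompose the orbit closure of $(Y,\Br\cup\{q\})$ into irreducible point markings. A map from $Y$ to a half-translation surface either is a translation covering or lifts to a translation covering of the orientation double cover. By primitivity, it is an isomorphism or the quotient by $J$. Theorem \ref{thm:AW} then shows that $q$ is alone in its irreducible piece. Since $q$ is not periodic, it moves freely, and marking it raises the dimension.
\end{proof}

By the Riemann--Hurwitz formula, $\delta(g_0-1)\le g-1$. Theorem \ref{thm:main} thus gives:

\begin{corollary}
All but at most $50(g-1)$ periodic points of $X$ lie over $\Br\cup J(\Br)$.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{thm:max}]
Put $N=\delta(g_0-1)$. The Riemann--Hurwitz formula gives $|\Br|\le2(g-1-N)$. A branch value has at most $\delta-1$ preimages, and its image under $J$ has at most $\delta$. By Lemma \ref{lem:cover},
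\begin{equation}\label{eq:total}
|\Per(X)|\le\delta\,|\Per(Y)|+2(g-1-N)(2\delta-1).
\end{equation}
There are two cases.

\begin{itemize}
\item[(a)] \textbf{The surface $Y$ has genus at least three.}
Here $2\delta\le N$. By Theorem \ref{thm:main}, the right side of \eqref{eq:total} is at most
\[
50N+2(g-1-N)(N-1)\ \le\ \tfrac12(g+25)^2-2g+2 .
\]
For $g\ge54$ this is less than $g^2+2g+5$.

\item[(b)] \textbf{The surface $Y$ has genus two.}
Here $N=\delta$. By Theorem \ref{thm:two}, the right side of \eqref{eq:total} is at most
\begin{equation}\label{eq:golden}
10\delta+(2g-2-2\delta)(2\delta-1)=g^2+2g+6-(g+2-2\delta)^2 .
\end{equation}
This is at most $g^2+2g+6$, and it is at most $g^2+2g+5$ when $g$ is odd. If $Y$ is not a golden eigenform, we can replace $10\delta$ by $8\delta$. The result is then less than $g^2+g+5$.
\end{itemize}

It remains to attain the bound. Let $Y$ have dense orbit in the golden eigenform locus. Put $\delta=\lfloor g/2\rfloor+1$ and $b=2g-2-2\delta$. Choose $q_1,\dots,q_b\in Y$ such that the $2b$ points $q_j$ and $Jq_j$ are distinct and not periodic.

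Define a cover of degree $\delta$ by its monodromy on standard generators of the fundamental group of $Y\setminus\{q_1,\dots,q_b\}$. Send one handle generator to a $\delta$-cycle and the other three to the identity. Send the loop around each $q_j$ to one fixed transposition. The surface relation holds because $b$ is even.

This cover $X$ is connected and has genus $g$. It is not a torus cover, since its absolute periods generate a finite index subgroup of those of $Y$. By Lemma \ref{lem:cover} it has exactly $10\delta+b(2\delta-1)$ periodic points. By \eqref{eq:golden}, this is the number in the theorem.
\end{proof}

\appendix
\section{Good Forms in Rank One}\label{app:good}

We use two results of Wright \cite{WrightCyl}.
\begin{itemize}
\item In rank one, a direction that contains a cylinder is periodic \cite[Theorem 1.5]{WrightCyl}.
\item The horocycle orbit closure of a horizontally periodic surface is obtained by twisting its cylinders through $t_1,\dots,t_k$ turns, where $t$ ranges over the smallest real subspace defined over $\QQ$ that contains the vector of moduli \cite[Corollary 3.4]{WrightCyl}.
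\end{itemize}
The rationality of the space of twists in the first half of the proof is well known; compare Mirzakhani--Wright \cite{MW}.

\begin{proof}[Proof of Lemma \ref{lem:good} in rank one]
The plane $\pr(V)$ is spanned by the classes of $\operatorname{Re}\omega$ and $\operatorname{Im}\omega$. If it were defined over $\QQ$, then $\cN$ would consist of torus covers. So there is an embedding $\sigma$ with $\pr(V^\sigma)\ne\pr(V)$. Put $V'=V^\sigma$. By Theorem \ref{thm:filip}, $F^\sigma$ is spanned by one form $\eta$, which is not proportional to $\omega$. We must normalize $\eta$ and find a point at which $B$ is invertible.

\emph{A torus of twists.}
Take a smooth point of $\cN$ with a horizontal cylinder. Scale it so that the core curve $\gamma_1$ has length one. Let $T\subset V$ and $T'\subset V'$ be the hyperplanes of classes that vanish on $\gamma_1$. Perturb $\operatorname{Im}\omega$ among the real points of $T$ so that it lies in no proper subspace of $T$ defined over $\bk$.

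The cylinder stays horizontal, so the new surface $u_1$ is horizontally periodic. Let its horizontal cylinders have core curves $\gamma_1,\dots,\gamma_k$ and circumferences $c_1,\dots,c_k$. Let $\gamma_j^*\in H^1(X,S;\ZZ)$ count upward crossings of $\gamma_j$. These classes are linearly independent.

Every horizontal saddle connection is annihilated by $\operatorname{Im}\omega$, and hence by all of $T$. This has two consequences. First, $\gamma_j=c_j\gamma_1$ as functionals on $V$. Thus $c_j\in\bk$, and $\gamma_j=\sigma(c_j)\gamma_1$ on $V'$. Second,
\[
T=\Bigl\{\sum_j t_jc_j\gamma_j^*\ :\ t\in L\Bigr\}
\]
for a subspace $L\subset\CC^k$. The class $\operatorname{Im}\omega$ corresponds to the vector of moduli. The smallest rational subspace containing this vector lies in $L$, by the description of the horocycle orbit closure. It equals $L$ by our choice of $\operatorname{Im}\omega$. So $L\cap\ZZ^k$ is a lattice in $L_\RR=L\cap\RR^k$.

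\emph{The average Jacobian.}
The class $\gamma_1$ is a nonzero real functional on $\pr(V')=\CC\eta\oplus\CC\bar\eta$, so $[\eta](\gamma_1)\neq0$. Normalize $\eta$ by $[\eta](\gamma_1)=[\omega](\gamma_1)$. For $t\in L_\RR$, let $\Phi(t)$ be the class of $\eta$ on the twisted surface $u_1+\sum t_jc_j\gamma_j^*$.

Translating $t$ by $t'\in L\cap\ZZ^k$ returns the same surface, with its marking changed by a multi-twist. This multi-twist preserves $V$. It is integral, so it also preserves $V'$. It fixes $\gamma_1$, and so the normalized form $\eta$ is unchanged. Therefore
\[
\Phi(t+t')=\Phi(t)+A(t'),\qquad\text{where}\quad A(t')=\sum_j t'_j\,\sigma(c_j)\,\gamma_j^* .
\]

The linear map $A\colon L\to T'$ is injective, and hence is an isomorphism. The difference $\Phi-A$ descends to the compact torus $L_\RR/(L\cap\ZZ^k)$. By Stokes' theorem, the average of $\det d\Phi$ over this torus equals $\det A$, which is not zero.

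At some point of the torus, then, $B$ maps $T$ isomorphically onto $T'$. Our normalization is homogeneous of degree one in $u$, so $Bu=[\eta]\notin T'$. Hence $B\colon V\to V'$ is an isomorphism at that point. It remains one on a neighborhood, in which we choose $U$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ApisaStrata} P. Apisa, \emph{$\mathrm{GL}_2\mathbb{R}$-invariant measures in marked strata: generic marked points, Earle--Kra for strata and illumination}, Geom. Topol. 24 (2020), 373--408.

\bibitem{ApisaTwo} P. Apisa, \emph{Periodic points in genus two: holomorphic sections over Hilbert modular varieties, Teichm\"uller dynamics, and billiards}, arXiv:1710.05505.

\bibitem{ASZ} P. Apisa, R. Saavedra and C. Zhang, \emph{Periodic points on the regular and double $n$-gon surfaces}, Geom. Dedicata 216 (2022).

\bibitem{AW} P. Apisa and A. Wright, \emph{Marked points on translation surfaces}, Geom. Topol. 25 (2021), 2913--2961.

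\bibitem{BU} G. Baldi and D. Urbanik, \emph{Effective atypical intersections and applications to orbit closures}, arXiv:2406.16628.

\bibitem{Brunella} M. Brunella, \emph{Birational Geometry of Foliations}, IMPA Monographs 1, Springer, 2015.

\bibitem{Buium} A. Buium, \emph{On a question of B. Mazur}, Duke Math. J. 75 (1994), 639--644.

\bibitem{CEFL} Z. Chowdhury, S. Everett, S. Freedman and D. Lee, \emph{Computing periodic points on Veech surfaces}, arXiv:2112.02698.

\bibitem{EFW} A. Eskin, S. Filip and A. Wright, \emph{The algebraic hull of the Kontsevich--Zorich cocycle}, Ann. of Math. 188 (2018), 281--313.

\bibitem{EM} A. Eskin and M. Mirzakhani, \emph{Invariant and stationary measures for the $\mathrm{SL}(2,\mathbb{R})$ action on moduli space}, Publ. Math. IH\'ES 127 (2018), 95--324.

\bibitem{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, \emph{Isolation, equidistribution, and orbit closures for the $\mathrm{SL}(2,\mathbb{R})$ action on moduli space}, Ann. of Math. 182 (2015), 673--721.

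\bibitem{FilipSS} S. Filip, \emph{Semisimplicity and rigidity of the Kontsevich--Zorich cocycle}, Invent. Math. 205 (2016), 617--670.

\bibitem{FilipSplit} S. Filip, \emph{Splitting mixed Hodge structures over affine invariant manifolds}, Ann. of Math. 183 (2016), 681--713.

\bibitem{Freedman} S. Freedman, \emph{Periodic points of Prym eigenforms}, J. Mod. Dyn. 20 (2024), 155--181.

\bibitem{GHS} E. Gutkin, P. Hubert and T. Schmidt, \emph{Affine diffeomorphisms of translation surfaces: periodic points, Fuchsian groups, and arithmeticity}, Ann. Sci. \'Ecole Norm. Sup. 36 (2003), 847--866.

\bibitem{LSW} N. Looper, J. Silverman and R. Wilms, \emph{A uniform quantitative Manin--Mumford theorem for curves over function fields}, arXiv:2101.11593.

\bibitem{Manin} Yu. I. Manin, \emph{Rational points of algebraic curves over function fields}, Izv. Akad. Nauk SSSR Ser. Mat. 27 (1963), 1395--1440.

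\bibitem{MW} M. Mirzakhani and A. Wright, \emph{The boundary of an affine invariant submanifold}, Invent. Math. 209 (2017), 927--984.

\bibitem{Moller} M. M\"oller, \emph{Periodic points on Veech surfaces and the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math. 165 (2006), 633--649.

\bibitem{Shinomiya} Y. Shinomiya, \emph{On holomorphic sections of Veech holomorphic families of Riemann surfaces}, arXiv:1211.3504.

\bibitem{WrightField} A. Wright, \emph{The field of definition of affine invariant submanifolds of the moduli space of abelian differentials}, Geom. Topol. 18 (2014), 1323--1341.

\bibitem{WrightCyl} A. Wright, \emph{Cylinder deformations in orbit closures of translation surfaces}, Geom. Topol. 19 (2015), 413--438.

\bibitem{BWright} B. Wright, \emph{Periodic points of Ward--Veech surfaces}, arXiv:2106.09116.

\end{thebibliography}

\end{document}
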